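\documentclass[10pt,a4paper,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\one}{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{questionintro}{Question}
\renewcommand{\thequestionintro}{\Alph{questionintro}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On the cohomology of smooth proper schemes over $\Z$\\ in degree at most $10$}
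\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Assuming the Riemann hypothesis for Dedekind zeta functions, we prove that the Hodge numbers of a smooth proper scheme over $\Z$ satisfy $h^{p,q}=0$ for $p\neq q$ and $p+q\leq 10$. Fontaine and Abrashkin proved this unconditionally for $p+q\leq 3$. More generally, we show under the same hypothesis that an irreducible $2$-adic Galois representation of $\Q$ which is unramified outside $2$, and crystalline at $2$ with Hodge--Tate weights in $[0,10]$, is a power of the cyclotomic character. Ramanujan's $\Delta$ shows that $10$ is optimal in this statement. For residually unipotent representations the result is unconditional. The proof combines a semistable reduction theorem for Wach modules with the explicit formula.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

\subsection{An open question}

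Let $X$ be a smooth proper scheme over $\Z$, and write $h^{p,q}(X)$ for the dimension of $H^q(X_\Q,\Omega^p)$. The familiar examples, such as flag varieties or smooth proper toric varieties, satisfy $h^{p,q}=0$ for $p\neq q$. We study the range in which this is forced.

\begin{questionintro}\label{q:geom}
For which $i$ do we have $h^{p,q}(X)=0$ for all smooth proper $X/\Z$ and all $p\neq q$ with $p+q=i$?
\end{questionintro}

The case $i=1$ is the theorem of Fontaine \cite{Fo85} and Abrashkin \cite{Ab87} that there is no nonzero abelian variety over $\Z$. The same authors later treated $i\leq 3$ \cite{Fo93,Ab89}. As far as we know, the only further degree in the literature is $i=4$, obtained by Abrashkin under the generalized Riemann hypothesis (see the survey \cite{Ab14}).

The expected answer includes all $i\leq 10$. This follows from the conjectural analytic properties of the $L$-functions of $X$ by Mestre's method \cite{Me}, or from the automorphy of the cohomology of $X$ and \cite[Thm.~F]{CL}; see \cite{Pa} for a recent account of these predictions. Those conjectures are out of reach for a general $X$.

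Question \ref{q:geom} has a counterpart for Galois representations. Let $G$ be the Galois group of the maximal extension of $\Q$ unramified outside $\{2,\infty\}$, and let $\chi:G\to\Z_2^\times$ be the cyclotomic character, to which we give the Hodge--Tate weight $-1$. A \emph{level one representation} will mean a continuous finite dimensional $\Q_2$-representation of $G$ which is crystalline at $2$. Its \emph{width} is the difference between its largest and its smallest Hodge--Tate weight. Larger coefficient fields are covered by restriction of scalars.

\begin{questionintro}\label{q:gal}
What is the smallest width of an irreducible level one representation which is not a power of $\chi$?
\end{questionintro}

The representation attached to Ramanujan's form $\Delta$ has width $11$. The Fontaine--Mazur and Langlands conjectures predict that nothing smaller exists, in any dimension.

\subsection{The main statements}

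We write GRH for the Riemann hypothesis for the Dedekind zeta functions of the Galois number fields unramified outside $\{2,\infty\}$. No assumption is made on any other $L$-function.

\begin{thmintro}\label{thm:A}
Assume {\rm GRH}. Let $X$ be a smooth proper scheme over $\Z$ and let $i\leq 10$. Then $H^i_{\rm et}(X_{\overline\Q},\Q_2)$ is zero if $i$ is odd, and is a direct sum of copies of $\Q_2(-i/2)$ if $i$ is even. In particular, $h^{p,q}(X)=0$ for $p\neq q$ and $p+q\leq 10$.
\end{thmintro}

For instance, under GRH \emph{there is no Calabi--Yau variety over $\Z$ of dimension between $1$ and $10$}. By Poincar\'e duality, all the cohomology of a smooth proper $\Z$-scheme of relative dimension $\leq 10$ is then of Tate type. Theorem \ref{thm:A} follows from the answer to Question \ref{q:gal}.

\begin{thmintro}\label{thm:B}
Assume {\rm GRH}. Every irreducible level one representation of width $\leq 10$ is a power of $\chi$.
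\end{thmintro}

The main step requires no hypothesis. Call a representation \emph{residually unipotent} if the semisimplification of its reduction modulo $2$ is trivial.

\begin{thmintro}\label{thm:C}
Every irreducible, residually unipotent, level one representation of width $\leq 10$ is a power of $\chi$.
\end{thmintro}

The representation of $\Delta$ is residually unipotent, so the bound $10$ is optimal in both Theorems \ref{thm:B} and \ref{thm:C}. The proof also shows that GRH can be omitted from Theorems \ref{thm:A} and \ref{thm:B} in degree, respectively width, at most $5$.

\subsection{Ideas of the proof and organization of the paper}

Like Fontaine and Abrashkin, we first control the reduction modulo $p$ by discriminant bounds, and then the representation itself. They use Fontaine--Laffaille theory, which requires $p$ to exceed the width and soon leads to root discriminants that are too large. We take $p=2$ for all widths, and use Wach modules instead.

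In Sect.~\ref{sec:wach} we attach to a lattice $T$ in a level one representation a module over $\F_2[[\mu]]$, which we call the \emph{model} of $T/2T$. We prove a congruence for the action of $5\in\Z_2^\times$ on it which is stronger than the usual axiom of Wach modules.

In Sect.~\ref{sec:pure} we assume that $T/2T$ is unipotent. A stable flag then has a sequence of integer \emph{degrees}, whose mean is the mean Hodge--Tate weight. A computation in rank two shows that in width $\leq 10$ the flag can always be modified so that this sequence is nondecreasing. In width $11$ this fails (Remark \ref{rem:eleven}). We then minimize the variance of the degrees over all lattices and flags, and find that for an irreducible representation the minimum is zero. This is a version of Langton's argument \cite{La}. The underlying Harder--Narasimhan theory is due to Fargues \cite{Fa}, and it was extended to Kisin modules by Levin and Wang-Erickson \cite{LWE} and by Peche Irissarry \cite{PI}. We prove directly what we need.

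In Sect.~\ref{sec:C} we bound the size of the models with constant degrees. It follows that the algebra generated by the image of $G$ is commutative, which gives Theorem \ref{thm:C}.

It remains to see that width $\leq 10$ forces residual unipotence. In dimension two this is Tate's theorem \cite{Ta}, for any width. In Sect.~\ref{sec:ram} we show that the field cut out by $T/2T$ has root discriminant at most $2^{21/4}=38.05\ldots$. Ramification bounds for arbitrary weights were obtained by Caruso and Liu \cite{CaL} and, by means of Wach modules, by \v{C}oupek \cite{Co}. The latter gives $2^6$ here, which is above the limit $44.76\ldots$ of the GRH discriminant bounds. In Sect.~\ref{sec:field} we construct a $2$-extension of $\Q$ of degree at least $8192$ that satisfies our ramification bound. In Sect.~\ref{sec:final} the explicit formula shows that a field containing it, and satisfying the same bound, has relative degree at most $13$. A theorem of Harbater then concludes. All the numerical computations can be done by hand.

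\subsection{Perspectives}

GRH is used once, in Proposition \ref{prop:twogroup}. We do not know how to remove it in widths $6$ to $10$, where Theorems \ref{thm:A} and \ref{thm:B} remain conditional. It would also be interesting to go one step further.

\begin{questionintro}
Can one show by similar methods that, up to twist, the only irreducible level one representation of width $11$ is that of $\Delta$?
\end{questionintro}

\section{Wach modules modulo $2$}\label{sec:wach}

\subsection{The Wach module of a lattice}

Fix an embedding $\overline\Q\to\overline\Q_2$, hence a map from $G_2=\Gal(\overline\Q_2/\Q_2)$ to $G$. Set $\Gamma=\Z_2^\times$, and let $H$ be the kernel of $\chi:G_2\to\Gamma$. The group $\Gamma$ is topologically generated by $c=-1$ and $\gamma=5$. By the Kronecker--Weber theorem, $\chi$ identifies the abelianization of $G$ with $\Gamma$.

Let $A=\Z_2[[\mu]]$, $q=1+\mu$ and $\xi=1+q$. We endow $A$ with the Frobenius $\varphi(q)=q^2$ and with the action of $\Gamma$ given by $q\mapsto q^a$ for $a\in\Gamma$. Then $(A,(\xi))$ is a prism. Let $C$ be the completion of $\overline\Q_2$, and let $\underline\zeta=(1,-1,\zeta_4,\dots)\in C^\flat$. The formula $q\mapsto[\underline\zeta^{1/2}]$ defines a $G_2$-equivariant map of prisms $A\to W(\cO_{C^\flat})$.

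By Bhatt and Scholze \cite[Thm.~5.6]{BS}, \'etale realization is an equivalence between prismatic $F$-crystals in vector bundles on $\Z_2$ and lattices in crystalline representations of $G_2$. Let $T$ be such a lattice, of rank $n$, and let $\mathcal E$ be its crystal. We set $N(T)=\mathcal E(A)$. This is the prismatic form of the Wach module of $T$ \cite{Be}. It is a free $A$-module of rank $n$, functorial in $T$, with a semilinear action of $\Gamma$ and an isomorphism $\varphi^*N(T)[1/\xi]\simeq N(T)[1/\xi]$. We have
\begin{equation}\label{eq:comp}
N(T)\otimes_A W(C^\flat)=T\otimes_{\Z_2}W(C^\flat),
\end{equation}
compatibly with $\varphi$ and $G_2$.

Let $P\in{\rm GL}_n(A[1/\xi])$ be the matrix of $\varphi$. Its elementary divisors over the discrete valuation ring $A_{(\xi)}$ are $\xi^{h_1},\dots,\xi^{h_n}$, where the $h_i$ are the Hodge--Tate weights. This may be checked over $B_{\rm dR}^+$, hence on the Breuil--Kisin module; see \cite[\S\S 6--7]{BS} and \cite[\S 1.2]{Ki}. If the weights lie in $[a,b]$, then since $A$ is factorial we obtain
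\begin{equation}\label{eq:height}
\xi^{-a}P\in{\rm M}_n(A),\qquad \xi^{b}P^{-1}\in{\rm M}_n(A),\qquad \det P\in\xi^{h_1+\dots+h_n}A^\times .
\end{equation}

\subsection{A congruence for the action of $\Gamma$}

The first assertion below is part of the classical definition of a Wach module. The second is related to the integral Sen operator of Bhatt and Lurie \cite{BL}; we give a direct proof.

\begin{lemma}\label{lem:cong}
For $N=N(T)$ we have $(c-1)N\subset\mu N$ and $(\gamma-1)N\subset(2\mu,\mu^2)N$.
\end{lemma}

\begin{proof}
Let $\sigma\in\Gamma$. Let $J$ be a proper ideal of $A$ which is stable under $\delta(x)=(\varphi(x)-x^2)/2$ and satisfies
\begin{equation}\label{eq:J}
\sigma(q)\equiv q\quad\text{and}\quad\sigma(\xi)/\xi\equiv1\pmod J .
\end{equation}
We claim that $(\sigma-1)N\subset JN$.

The ring $A'=\{(x,y)\in A\times A: x\equiv y\bmod J\}$ is a $\delta$-subring of $A\times A$. It is local, and finite over the diagonal copy of $A$. The element $(\xi,\xi)$ is distinguished and is not a zero divisor, so it makes $A'$ a prism, which is bounded because $A'$ is noetherian. The diagonal $A\to A'$ and the two projections $A'\to A$ are maps of prisms. By \eqref{eq:J}, so is the map $({\rm id},\sigma):A\to A'$, since $(1,\sigma(\xi)/\xi)$ is a unit of $A'$.

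The crystal property for the diagonal gives $\mathcal E(A')=N\otimes_AA'$. So the maps $p_1,p_2:\mathcal E(A')\to N$ induced by the projections agree modulo $JN$. For $x\in N$, let $x'\in\mathcal E(A')$ be its image under the map induced by $({\rm id},\sigma)$. Then $p_1(x')=x$ and $p_2(x')=\sigma(x)$, which proves the claim.

For $\sigma=c$ we take $J=(\mu)$, noting that $\delta(\mu)=\mu$. For $\sigma=\gamma$ we take $J=(2\mu,\mu^2)$. It is stable under $\delta$ because $\delta(2\mu)=2\mu-\mu^2$ and $\delta(\mu^2)=2\mu^2+2\mu^3$. Modulo $J$ we have $q^k\equiv1+k\mu$, hence $q^5\equiv q$ and
$$\gamma(\xi)/\xi=1-q+q^2-q^3+q^4\equiv1+2\mu\equiv1. \qedhere$$
\end{proof}

\subsection{Models}

Set $\cO=\F_2[[\mu]]$ and $E=\F_2((\mu))\subset C^\flat$, and normalize the valuation $v$ by $v(\mu)=1$. The valuation of a vector or a matrix is the minimum of the valuations of its entries. The theory of the field of norms identifies $H$ with $\Gal(E^{\rm sep}/E)$. For a finite dimensional $\F_2$-representation $U$ of $G$, put $D(U)=(U\otimes E^{\rm sep})^H$. This is an exact functor, and $D(U)$ is an $E$-vector space of dimension $\dim U$ with actions of $\varphi$ and $\Gamma$.

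Set $z=1/\mu$. We have $c(\mu)=\mu/(1+\mu)$ and $\gamma(\mu)=\mu+\mu^4+\mu^5$ in $\cO$, hence
\begin{equation}\label{eq:z}
c(z)=z+1,\qquad v(\gamma(z)-z)=2,\qquad(c-1)\cO\subset\mu^2\cO,\qquad(\gamma-1)\cO\subset\mu^4\cO .
\end{equation}

\begin{definition}\label{def:model}
A \emph{model of type $[a,b]$} is a finite dimensional $\F_2$-representation $U$ of $G$ together with a $\Gamma$-stable $\cO$-lattice $M\subset D(U)$ such that:
\begin{itemize}
\item[(M1)] the matrix $P$ of $\varphi$ in a basis of $M$ satisfies $v(P)\geq a$ and $v(P^{-1})\geq-b$;
\item[(M2)] $(c-1)M\subset\mu M$ and $(\gamma-1)M\subset\mu^2M$.
\end{itemize}
A \emph{morphism} is a map of representations carrying the first lattice into the second. We usually omit $M$ from the notation.
\end{definition}

Let $T$ be a stable lattice in a level one representation with weights in $[a,b]$. By \eqref{eq:comp}, \eqref{eq:height} and Lemma \ref{lem:cong}, the lattice $N(T)/2N(T)$ makes $T/2T$ a model of type $[a,b]$, functorially in $T$.

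We give a subrepresentation $U'$ of a model $U$ the lattice $M\cap D(U')$, and we give $U/U'$ the image of $M$. Both are models of the same type, since $\varphi$, $c$ and $\gamma$ are block triangular in an adapted basis of $M$. Replacing $M$ with $\mu^{-s}M$ preserves (M2) and changes the type to $[a-s,b-s]$.

Let $X$ be the matrix whose columns are the coordinates of a basis of $M$ in a basis of $U$. Then $\varphi(X)=XP$. We define the \emph{degree} of the model as
$$\deg U=v(\det X)=v(\det P).$$
We have $\deg U=\deg U'+\deg U/U'$. If $f:U\to U'$ is a bijective morphism, then
\begin{equation}\label{eq:bij}
\deg U\geq\deg U',\quad\text{with equality if and only if $f$ is an isomorphism of models.}
\end{equation}
By \eqref{eq:height}, the degree of $T/2T$ is the sum of the Hodge--Tate weights.

\begin{lemma}\label{lem:neighbour}
Let $T$ be as above, let $U'$ be a subrepresentation of $T/2T$, and let $T'\subset T$ be its inverse image. Then the submodel $2T/2T'$ of $T'/2T'$ is isomorphic to $(T/2T)/U'$. The quotient model is isomorphic to $U'$, by the map induced by $T'\subset T$.
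\end{lemma}

\begin{proof}
Multiplication by $2$ and the inclusion induce bijective morphisms
$$(T/2T)/U'\to2T/2T'\qquad\text{and}\qquad(T'/2T')/(2T/2T')\to U'.$$
As $T/2T$ and $T'/2T'$ have the same degree, equality holds in \eqref{eq:bij} for both.
\end{proof}

\section{Lattices with pure reduction}\label{sec:pure}

In this section and the next, all models are unipotent as representations of $G$. A model of dimension one is $(\F_2,\mu^j\cO)$, where $j\in\Z$ is its degree. A \emph{flag} of a model $U$ is a complete flag of subrepresentations. The \emph{degrees} $(d_1,\dots,d_n)$ of the flag are those of its graded pieces, starting from the stable line. They lie in $[a,b]$ if $U$ has type $[a,b]$.

\subsection{Models of dimension two}

Let $U$ be a model of type $[a,b]$ with a flag of degrees $(j,k)$, and set $m=j-k$. Choose a basis $t_1,t_2$ of $U$ adapted to the flag. Then $\sigma t_2=t_2+\varepsilon(\sigma)t_1$ for a character $\varepsilon:G\to\Z/2$. As $\varepsilon$ factors through $\Gamma$, we have $D(U)=U\otimes E$. So $M$ has a basis
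$$e_1=\mu^jt_1,\qquad e_2=\mu^k(t_2+gt_1),\qquad\text{with }g\in E .$$
Write $\wp(g)=g^2+g$. For $\sigma\in\Gamma$ we find
$$\sigma e_2=(\sigma\mu/\mu)^k\big(e_2+\mu^{-m}((\sigma-1)g+\varepsilon(\sigma))e_1\big),\qquad\varphi e_2=\mu^ke_2+\mu^{k-m}\wp(g)e_1 .$$
Therefore (M2) gives
\begin{equation}\label{eq:two}
(c-1)g+\varepsilon(c)\in\mu^{m+1}\cO,\qquad(\gamma-1)g+\varepsilon(\gamma)\in\mu^{m+2}\cO .
\end{equation}
Suppose that $g$ has a pole of order $d\geq1$. The off-diagonal entries of $P$ and $P^{-1}$ then have valuations $k-m-2d$ and $-(k+2m+2d)$, and (M1) gives
\begin{equation}\label{eq:width}
b-a\geq3m+4d .
\end{equation}

\begin{lemma}\label{lem:swap}
Assume $b-a\leq10$ and $j>k$. Then $U$ has a flag of degrees $(j',j+k-j')$ with $k\leq j'<j$.
\end{lemma}

\begin{proof}
Suppose that $g$ has a pole. It is simple by \eqref{eq:width}, as $m\geq 1$. By \eqref{eq:z}, the valuation of $(\gamma-1)g+\varepsilon(\gamma)$ is then $0$ or $2$. This contradicts \eqref{eq:two}, as $m+2\geq3$.

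So $g\in\cO$, and \eqref{eq:two} shows that $\varepsilon=0$. After replacing $t_2$ with $t_2+t_1$ if necessary, we have $v(g)\geq1$. The line $\F_2t_2$ is stable. As $\mu^xt_2=\mu^{x-k}e_2+\mu^{x-j}ge_1$, its degree is $j'=\max(k,j-v(g))$.
\end{proof}

\begin{remark}\label{rem:eleven}
Take $(j,k)=(6,5)$ and $g=z^2$, and let $\varepsilon$ be the character of $\Q(\sqrt{-1})$. The formulas above show that this is a model of type $[0,11]$. Its only flag has degrees $(6,5)$. So Lemma \ref{lem:swap} fails exactly from the width of $\Delta$ on.
\end{remark}

\begin{lemma}\label{lem:sort}
Let $U$ be a model of type $[a,b]$ with $b-a\leq10$, with a flag of degrees $(d_i)$. Then $U$ has a flag whose degrees $(d_i')$ are nondecreasing and satisfy $\sum d_i'^{\,2}\leq\sum d_i^2$. In case of equality, $(d_i')$ is a permutation of $(d_i)$.
\end{lemma}

\begin{proof}
If $d_i>d_{i+1}$, apply Lemma \ref{lem:swap} to the corresponding subquotient of dimension two. The new flag has a lexicographically smaller sequence of degrees, so the process stops. Each step either exchanges $d_i$ and $d_{i+1}$ or strictly decreases the sum of squares.
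\end{proof}

\subsection{Pure models}

\begin{definition}
A model is \emph{pure of slope $s\in\Z$} if it has a flag all of whose degrees are equal to $s$. A subrepresentation $U'$ of such a model is \emph{strict} if $\deg U'=s\dim U'$.
\end{definition}

An extension of two pure models of slope $s$ is clearly pure of slope $s$.

\begin{lemma}\label{lem:pure}
\begin{itemize}
\item[(i)] If $U$ has a flag with all degrees $\geq s$, so does every submodel. If $U$ has a flag with all degrees $\leq s$, so does every quotient.
\item[(ii)] If $U$ is pure of slope $s$ and $U'\subset U$ is strict, then $U'$ and $U/U'$ are pure of slope $s$.
\item[(iii)] A morphism $f:U\to U'$ of pure models of slope $s$ has strict kernel and strict image, and $U/\ker f\to{\rm im}\,f$ is an isomorphism of models.
\end{itemize}
\end{lemma}

\begin{proof}
Each graded piece of the flag induced on a submodel maps bijectively to a graded piece of $U$. Each graded piece of the flag induced on a quotient receives a bijective morphism from a graded piece of $U$. So (i) follows from \eqref{eq:bij}, and (ii) follows from (i). For (iii), let $r$ be the rank of $f$. Then $sr\geq\deg(U/\ker f)\geq\deg({\rm im}\,f)\geq sr$, by (i) and \eqref{eq:bij}.
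\end{proof}

\subsection{Semistable reduction}

\begin{prop}\label{prop:langton}
Let $V$ be an irreducible, residually unipotent, level one representation of width $\leq10$. Then $V$ contains a stable lattice $T$ such that $T/2T$ is pure. Its slope is the mean of the Hodge--Tate weights of $V$.
\end{prop}

\begin{proof}
Among all pairs consisting of a stable lattice $T_0$ and a flag of $T_0/2T_0$, choose one for which $\sum d_i^2$ is minimal. By Lemma \ref{lem:sort} we may assume $d_1\leq\dots\leq d_n$. Suppose for a contradiction that
$$s=d_1=\dots=d_r<d_{r+1}\quad\text{for some }1\leq r<n.$$
Let $U_0$ be the member of the flag of dimension $r$, and let $T_1\subset T_0$ be its inverse image.

By Lemma \ref{lem:neighbour}, $T_1/2T_1$ has a flag of degrees $(d_{r+1},\dots,d_n,d_1,\dots,d_r)$. By Lemma \ref{lem:sort} and minimality, it also has a flag of degrees $(d_1,\dots,d_n)$. Let $U_1$ be the member of dimension $r$ of this last flag.

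The inclusion $T_1\subset T_0$ induces a morphism $U_1\to U_0$ of pure models of slope $s$. Its kernel is pure of slope $s$ by Lemma \ref{lem:pure} (ii) and (iii). It is also a submodel of $2T_0/2T_1$, which has a flag with all degrees $\geq s+1$. So it is zero by Lemma \ref{lem:pure} (i), and $U_1\to U_0$ is bijective.

Repeating the construction, we get stable lattices $T_0\supset T_1\supset T_2\supset\cdots$ with $[T_0:T_i]=2^{i(n-r)}$, such that the image of each $T_i$ with $i\geq 1$ in $T_0/2T_0$ is $U_0$. By compactness, $\bigcap T_i$ also has image $U_0$. It is thus a nonzero stable submodule of infinite index in $T_0$, which contradicts the irreducibility of $V$.

So $T_0/2T_0$ is pure. Its degree is the sum of the weights, which gives the slope.
\end{proof}

\section{Proof of Theorem \ref{thm:C}}\label{sec:C}

\subsection{Reduction to a bound on pure models}

Let $\one$ denote the model $(\F_2,\cO)$.

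\begin{prop}\label{prop:small}
Let $U$ be a pure model of slope $0$ and type $[-\alpha,\beta]$, with $\alpha+\beta\leq10$. Assume that the space of morphisms $U\to\one$ has dimension $\leq1$. Then $\dim U\leq4$. If moreover $\alpha,\beta\leq5$, then $\dim U\leq3$.
\end{prop}

We first explain why this implies Theorem \ref{thm:C}. Let $V$ be as in that theorem, with extreme weights $a\leq b$ and mean weight $s$. Let $B\subset{\rm End}(V)$ be the $\Q_2$-algebra spanned by the image of $G$. It is a simple algebra. With $G$ acting by left multiplication, it is a direct sum of copies of $V$.

By Proposition \ref{prop:langton}, $B$ contains a stable lattice $R$ such that $R/2R$ is pure of slope $s$. After scaling we may assume $1\in R$. Any such $R$ contains the $\Z_2$-span of the image of $G$, which is a lattice. We may thus choose $R$ minimal with these two properties.

No proper strict subrepresentation $U'$ of $R/2R$ contains the class of $1$. Otherwise its inverse image would be a smaller stable lattice containing $1$, whose reduction is pure by Lemmas \ref{lem:neighbour} and \ref{lem:pure} (ii). By Lemma \ref{lem:pure} (iii), a morphism $R/2R\to(\F_2,\mu^s\cO)$ is therefore determined by its value at $1$. After multiplying the $\cO$-lattice by $\mu^{-s}$, we may apply Proposition \ref{prop:small} with $\alpha=s-a$ and $\beta=b-s$. We obtain $\dim B\leq4$.

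Suppose that $B$ is not commutative. Then it is a central simple algebra of dimension $4$. Over a finite extension of $\Q_2$, the representation $B$ is a sum of two copies of a representation of dimension two. So its weights are $a,a,b,b$, and $\alpha=\beta\leq5$. This gives $\dim B\leq3$, a contradiction.

Hence $B$ is commutative, and $V\otimes\overline\Q_2$ is a sum of characters of $G$ which are crystalline at $2$. Such a character agrees with a power of $\chi$ on the inertia group at $2$. By Minkowski's theorem, it is that power of $\chi$. As $V$ is irreducible, this proves Theorem \ref{thm:C}. \qed

\subsection{The radical filtration}

We turn to the proof of Proposition \ref{prop:small}. Set $U^0=U$, and let $U^{i+1}$ be the intersection of the kernels of all the morphisms $U^i\to\one$. By Lemma \ref{lem:pure}, each $U^i$ is pure, we have $U^i=0$ for large $i$, and $\gr^i=U^i/U^{i+1}$ is a direct sum of copies of $\one$. By assumption $\dim\gr^0\leq1$.

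Consider first a subquotient of $U$ which is an extension of $\one$ by $\one$. It is described as in \S 3.1, with $j=k=0$, by an element $g\in E$ that matters only modulo $\cO$. By \eqref{eq:width}, its pole has order $\leq2$. So we may take $g$ in
$$\Omega=\F_2y_1\oplus\F_2y_2,\qquad\text{where }y_1=z\text{ and }y_2=z^2+z .$$
For $g\in\Omega$, let $\bar g\in\F_2$ be the coefficient of $y_1$ in $g$. By \eqref{eq:z} we have $c(g)=g+\bar g$ and $(\gamma-1)g\in\mu^2\cO$. So \eqref{eq:two} determines the action of $G$:
\begin{equation}\label{eq:eps}
\varepsilon=\bar g\,\varepsilon_0,\qquad\text{where $\varepsilon_0:G\to\Z/2$ is the character of }\Q(\sqrt{-1}).
\end{equation}

We apply this to the subquotients of $U^i/U^{i+2}$. We obtain unique linear maps $\theta_1,\theta_2:\gr^i\to\gr^{i+1}$ with the following property. For $t\in\gr^i$, and any lift $\tilde t$ of $t$, the element
$$\tilde t+y_1\,\theta_1(t)+y_2\,\theta_2(t)$$
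belongs to the lattice of $U^i/U^{i+2}$.

The images of $\theta_1$ and $\theta_2$ span $\gr^{i+1}$. Indeed, suppose that they lie in a hyperplane. By \eqref{eq:eps}, the quotient of $U^i/U^{i+2}$ by this hyperplane is then a direct sum of copies of $\one$. This contradicts the definition of $U^{i+1}$.

So $\bigoplus_i\gr^i$ is generated by a single vector $t\in\gr^0$ under $\theta_1$ and $\theta_2$. As $\alpha$ and $\beta$ are not both $\geq6$, the lemma below shows that it is spanned by $t$, $\theta_1t$, $\theta_2t$ and at most one of $\theta_1\theta_2t$ and $\theta_2\theta_1t$. Neither of the last two is needed if $\alpha,\beta\leq5$. This proves Proposition \ref{prop:small}. \qed

\begin{lemma}
We have $\theta_1^2=\theta_2^2=0$. Moreover $\theta_1\theta_2=0$ if $\alpha\leq5$, and $\theta_2\theta_1=0$ if $\beta\leq5$.
\end{lemma}

\begin{proof}
Fix a nonzero $t\in\gr^i$ and a nonzero linear form $\lambda$ on $\gr^{i+2}$. Set $n_{kl}=\lambda(\theta_k\theta_lt)$ for $k,l\in\{1,2\}$. We may assume that these are not all zero.

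Consider the subquotient of $U^i/U^{i+3}$ with successive layers $\F_2t$, $\gr^{i+1}$ and $\gr^{i+2}/\ker\lambda$. Choose a basis $t_0,t_1,\dots,t_r,t_*$ adapted to these layers, with $t_0$ lifting $t$. The lattice has a basis
$$e_*=t_*,\qquad e_\nu=t_\nu+h_\nu t_*\quad(1\leq\nu\leq r),\qquad e_0=t_0+\sum_\nu g_\nu t_\nu+y\,t_*,$$
with $g_\nu,h_\nu\in\Omega$ and $y\in E^{\rm sep}$. By the definition of $\theta_1$ and $\theta_2$,
\begin{equation}\label{eq:tensor}
\sum_\nu h_\nu\otimes g_\nu=\sum_{k,l}n_{kl}\;y_k\otimes y_l\qquad\text{in }\Omega\otimes_{\F_2}\Omega .
\end{equation}

\emph{The action of $G$.} By \eqref{eq:eps}, there is a function $\kappa:G\to\F_2$ such that
$$\sigma t_\nu=t_\nu+\bar h_\nu\varepsilon_0(\sigma)t_*,\qquad\sigma t_0=t_0+\varepsilon_0(\sigma)\sum_\nu\bar g_\nu t_\nu+\kappa(\sigma)t_* .$$
As $\sum\bar h_\nu\bar g_\nu=n_{11}$, we have $\kappa(\sigma\tau)=\kappa(\sigma)+\kappa(\tau)+n_{11}\varepsilon_0(\sigma)\varepsilon_0(\tau)$. Taking for $\sigma=\tau$ a complex conjugation, we find $n_{11}=0$. So $\kappa$ is a character. Thus $H$ acts trivially on our subquotient, and $y\in E$.

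\emph{The action of $c$.} Using $c(g_\nu)=g_\nu+\bar g_\nu$ and $n_{11}=0$, we compute
$$ce_0-e_0=\Big((c-1)y+\sum_\nu\bar h_\nu g_\nu+\kappa(c)\Big)e_* .$$
By \eqref{eq:tensor} we have $\sum\bar h_\nu g_\nu=n_{12}\,y_2$, so
\begin{equation}\label{eq:cy}
(c-1)y\equiv n_{12}(z^2+z)\pmod\cO .
\end{equation}

\emph{The action of $\varphi$.} We have $\varphi e_\nu=e_\nu+\wp(h_\nu)e_*$ and $\varphi e_0=e_0+\sum\wp(g_\nu)e_\nu+fe_*$, where
$$f=\wp(y)+\sum_\nu h_\nu\wp(g_\nu).$$
So $P$ has the entries $\wp(g_\nu)$, $\wp(h_\nu)$ and $f$. The matrix $P^{-1}$ has the entries $\wp(g_\nu)$, $\wp(h_\nu)$ and $f'=f+\sum\wp(h_\nu)\wp(g_\nu)$. Note that $\wp(y_1)=z^2+z$ and $\wp(y_2)=z^4+z$.

As some $n_{kl}$ with $(k,l)\neq(1,1)$ is nonzero, one of the $g_\nu$ or $h_\nu$ has a double pole. By (M1) we get $\alpha,\beta\geq4$, hence $\alpha,\beta\leq6$. So $f$ and $f'$ have poles of order $\leq6$. Now
$$f+f'=(n_{12}+n_{21})(z^2+z)(z^4+z)+n_{22}(z^4+z)^2,$$
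which forces $n_{22}=0$. We then have
$$f=\wp(y)+n_{12}\,z(z^4+z)+n_{21}(z^2+z)^2 .$$
So $y$ has a pole of order $\leq3$. We have $(c-1)z^3=z^2+z+1$, whereas $(c-1)z^2=(c-1)z=1$. Thus \eqref{eq:cy} shows that the coefficient of $z^3$ in $y$ is $n_{12}$. It follows that the coefficient of $z^6$ is $n_{12}$ in $f$, and is $n_{21}$ in $f'$. By (M1), $n_{12}=0$ if $\alpha\leq5$, and $n_{21}=0$ if $\beta\leq5$.
\end{proof}

\section{The ramification bound}\label{sec:ram}

We number ramification groups as in \cite[Chap.~IV]{Se}. A Galois extension of local fields with group $\cG$ has \emph{breaks $\leq u_0$} if $\cG^u=1$ for all $u>u_0$. For a Galois number field, this refers to a completion above $2$. The condition is stable under composita.

\begin{prop}\label{prop:ram}
Let $T$ be a stable lattice in a level one representation with weights in $[0,w]$. The field cut out by $T/2T$ has breaks $\leq17/4$ if $w=10$, and breaks $\leq13/4$ if $w=5$.
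\end{prop}

Let $\rho$ be the representation on $T/2T$, which is no longer assumed unipotent, and let $M$, $P$ and $X$ be as in \S 2.3. The relations $\varphi(X)=XP$ and $\varphi(\mu^wX^{-1})=(\mu^wP^{-1})(\mu^wX^{-1})$ show that
\begin{equation}\label{eq:X}
v(X)\geq0\qquad\text{and}\qquad v(X^{-1})\geq-w .
\end{equation}
The entries of $X$ generate the extension $E'/E$ cut out by $\rho|_H$. Let $e$ be its ramification index.

\subsection{The bound over $E$}

We follow the method of Fontaine \cite{Fo85}. For a real number $m>1$, one says that $E'/E$ has property $({\rm P}_m)$ if the following holds. Whenever $F/E$ is a finite extension and there is an $\cO$-algebra map $\eta:\cO_{E'}\to\cO_F/\{v\geq m\}$, the field $E'$ embeds into $F$ over $E$. By \cite[Prop.~1.5]{Fo85} and \cite[Prop.~3.3]{Yo}, property $({\rm P}_m)$ implies that $E'/E$ has breaks $\leq m-1$.

\begin{lemma}\label{lem:Pm}
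The extension $E'/E$ has breaks $\leq2w-1$.
\end{lemma}

\begin{proof}
We check $({\rm P}_m)$ for all $m>2w$. The equation $\varphi(x)=xP$, in a row vector $x$, has exactly $2^n$ solutions over an algebraic closure of $E$. They are the $\F_2$-linear combinations of the rows of $X$. A nonzero solution satisfies $2v(x)\leq v(x)+w$, that is $v(x)\leq w$.

Let $x$ be a solution, and let $x_1\in\cO_F^n$ lift $\eta(x)$. Then $v(\varphi(x_1)-x_1P)\geq m$. As $m-w>w$, the map
$$y\mapsto(\varphi(x_1)-x_1P+\varphi(y))P^{-1}$$
is a contraction of $\{y\in F^n:v(y)\geq m-w\}$. Its fixed point gives a solution $\tilde x=x_1+y$ in $F^n$. It is the only solution with $v(\tilde x-x_1)>w$, so the map $x\mapsto\tilde x$ is additive.

As $m>1$, the map $\eta$ sends a uniformizer of $E'$ to an element of valuation $1/e$. So it preserves valuations $<m$. For $x\neq0$ we deduce $v(x_1)=v(x)\leq w$, hence $\tilde x\neq0$. Thus all the solutions lie in $F^n$, and $F$ contains $E'$.
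\end{proof}

\subsection{Proof of Proposition \ref{prop:ram}}

Set $k=4$ if $w=10$, and $k=3$ if $w=5$. Let $L_\infty$ be the compositum of $\Q_2(\zeta_{2^\infty})$ and of the field cut out by $\rho|_{G_2}$. Set $\cG=\Gal(L_\infty/\Q_2)$ and $\cH=\Gal(L_\infty/\Q_2(\zeta_{2^\infty}))=\Gal(E'/E)$.

The upper filtration of $\Gamma=\Gal(\Q_2(\zeta_{2^\infty})/\Q_2)$ is $\Gamma^u=1+2^{\lceil u\rceil}\Z_2$ for $u>0$. Its Herbrand function $\psi$ satisfies $\psi(j)=2^j-1$ for integers $j\geq0$, and is linear in between. In particular $\psi(k+1/4)=2w-1$. The field $E'$ is the field of norms of $L_\infty$, and by Wintenberger \cite[\S 3.3]{Wi} we have, for $u>0$:
\begin{itemize}
\item[(a)] $\cG^u\cap\cH=\cH^{\psi(u)}$;
\item[(b)] $e\cdot v(\sigma x-x)\geq\psi_{E'/E}(\psi(u))+1$ for all $\sigma\in\cG^u$ and $x\in\cO_{E'}$.
\end{itemize}

Let $k+1/4<u\leq k+1$. By (a) and Lemma \ref{lem:Pm}, the group $\cG^u$ maps isomorphically onto $\Gamma^u=1+2^{k+1}\Z_2$. Hence $\cG^u=\cG^{k+1}$. It is therefore enough to show $\rho(\sigma)=1$ for $\sigma\in\cG^{k+1}$.

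By Lemma \ref{lem:Pm}, the function $\psi_{E'/E}$ has slope $e$ beyond $2w-1$. So (b) gives
$$v(\sigma(X)-X)\geq2^{k+1}-2w>w,$$
the middle term being $12$ for $w=10$ and $6$ for $w=5$.

By (M2) we have $(\gamma-1)\mu^jM\subset\mu^{j+2}M$ for all $j$. So $\gamma^{2^{k-1}}-1=(\gamma-1)^{2^{k-1}}$ sends $M$ into $\mu^{2^k}M$. As $\gamma^{2^{k-1}}$ topologically generates $1+2^{k+1}\Z_2$, the matrix $Q$ of $\sigma$ in the basis of $M$ satisfies $v(Q-1)\geq2^k>w$.

Finally, we have $\rho(\sigma)\sigma(X)=XQ$. By \eqref{eq:X}, the matrix
$$\rho(\sigma)-1=(XQ-\sigma(X))\,\sigma(X)^{-1}$$
has positive valuation. Its entries lie in $\F_2$, so it is zero. \qed

\section{A large $2$-extension with small breaks}\label{sec:field}

A \emph{$2$-field} will mean a totally imaginary Galois extension of $\Q$, of degree a power of $2$, which is unramified outside $\{2,\infty\}$.

\begin{prop}\label{prop:field}
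There is a $2$-field of degree $32$ with breaks $\leq13/4$, and a $2$-field of degree at least $8192$ with breaks $\leq17/4$.
\end{prop}

\subsection{Quadratic characters of a $2$-field}

The prime $2$ is totally ramified in a $2$-field. Indeed, a proper subgroup of a $2$-group lies in a subgroup of index $2$, and $2$ ramifies in each of $\Q(\sqrt{-1})$ and $\Q(\sqrt{\pm2})$.

Let $K$ be a $2$-field of degree $n$, let $k$ be its completion at $2$, and let $U_k^j$ be the higher unit groups. Let $Y(K)$ be the group of characters $\Gal(\overline\Q/K)\to\Z/2$ that are unramified outside $2$. A nontrivial $\eta\in Y(K)$ is ramified at $2$, because the Galois closure over $\Q$ of the field that it cuts out is a $2$-field. Its \emph{break} is the largest $j$ such that $\eta$, viewed as a character of $k^\times$, is nontrivial on $U_k^j$. This is the break of the corresponding quadratic extension of $k$. We denote by $\cB(K)$ the set of these breaks.

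We recall some standard facts on the space $k^\times/k^{\times2}$, of dimension $n+2$, which is identified with its dual by the Hilbert symbol \cite[Chap.~XIV--XV]{Se}. Let $Z_j$ be the space of characters that are trivial on $U_k^{j+1}$. Then $Z_0$ is the unramified line. The quotient $Z_j/Z_{j-1}$ has dimension $1$ if $j=2n$ or if $j<2n$ is odd, and is zero for the other $j\geq 1$. For $0\leq j<2n$, the orthogonal of $Z_j$ is $Z_{2n-1-j}$.

\begin{lemma}\label{lem:dual}
For each odd $j$ with $0<j<2n$, exactly one of $j$ and $2n-j$ lies in $\cB(K)$.
\end{lemma}

\begin{proof}
We have seen that $Y=Y(K)$ injects into $k^\times/k^{\times2}$. It has dimension $\geq n/2+1$, by Dirichlet's theorem for the units of $\cO_K[1/2]$. It is isotropic by Hilbert reciprocity. So $Y=Y^\perp$, and for any subspace $Z$ we have
$$\dim(Y\cap Z^\perp)-\dim(Y\cap Z)=n/2+1-\dim Z.$$
We conclude by comparing the cases $Z=Z_{j-1}$ and $Z=Z_j$.
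\end{proof}

Let $j_0=\min\cB(K)$. There is a unique $\eta_0\in Y(K)$ with break $j_0$. It is thus invariant under $\Gal(K/\Q)$, and it cuts out a $2$-field $K'$ of degree $2n$.

\begin{lemma}\label{lem:step}
The set $\cB(K')$ contains $2j-j_0$ for each $j\in\cB(K)$ with $j>j_0$. Every element of $\cB(K')$ smaller than $\min(3j_0,j_0+2n)$ is of this form.
\end{lemma}

\begin{proof}
Let $k'$ be the completion of $K'$. If $\eta\in Y(K)$ has break $j>j_0$, its restriction to $K'$ has break $\psi_{k'/k}(j)=2j-j_0$. This is the first assertion.

Let $\eta'\in Y(K')$ be nontrivial, with break $j'<\min(3j_0,j_0+2n)$. Its corestriction lies in $Y(K)$, and is given at $2$ by the restriction of $\eta'$ to $k^\times\subset k'^\times$. Let $\varpi'$ be a uniformizer of $k'$ and let $\varpi$ be its norm to $k$. Then $\varpi/\varpi'^{\,2}\in U_{k'}^{j_0}$. For $i\geq j_0$, the element
$$(1+\varpi^i)-(1+\varpi'^{\,i})^2=\varpi^i-\varpi'^{\,2i}-2\varpi'^{\,i}$$
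has valuation $\geq\min(2i+j_0,\,i+2n)>j'$ in $k'$. So $\eta'$ is trivial on $1+\varpi^i$. As the residue field is $\F_2$, these elements topologically generate $U_k^{j_0}$. By the minimality of $j_0$, the corestriction of $\eta'$ is therefore trivial.

The sequence $Y(K)\to Y(K')\to Y(K)$ given by restriction and corestriction is exact. So $\eta'$ is the restriction of some $\eta\in Y(K)\smallsetminus\{0,\eta_0\}$, and $\eta$ has break $>j_0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:field}}

We start from $K_2=\Q(\sqrt{-1})$ and set $K_{2n}=K_n'$, so that $K_n$ has degree $n$. The extension $K_2/\Q$ has break $1$, and $\Q(\zeta_8)/K_2$ has break $3$. So $3\in\cB(K_2)$, and $1\notin\cB(K_2)$ by Lemma \ref{lem:dual}.

As long as $\min(3j_0,j_0+2n)>2n$, Lemma \ref{lem:step} determines $\cB(K_{2n})\cap[1,2n]$ from $\cB(K_n)$. Lemma \ref{lem:dual} then gives the other odd elements of $\cB(K_{2n})$. We obtain the following table.

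\begin{center}
\begin{tabular}{c|c|l|c|c}
$n$ & $\cB(K_n)\cap[1,n]$ & first odd elements $>n$ & $j_0$ & $\min(3j_0,j_0+2n)$\\ \hline
$2$ & $\emptyset$ & $3$ & $3$ & $7$\\
$4$ & $\emptyset$ & $5,7$ & $5$ & $13$\\
$8$ & $\emptyset$ & $9,11,13,15$ & $9$ & $25$\\
$16$ & $\{13\}$ & $17,21,23,25$ & $13$ & $39$\\
$32$ & $\{21,29\}$ & $33,37,39,41,45$ & $21$ & $63$
\end{tabular}
\end{center}

By the last line and Lemma \ref{lem:step}, the set $\cB(K_{64})$ contains $37,45,53,57,61$ and $69$. By Lemma \ref{lem:dual}, it also contains $63$ or $65$. So the characters of $Y(K_{64})$ with break $\leq69$ span a space of dimension at least $7$. This space is stable under $\Gal(K_{64}/\Q)$. It cuts out a $2$-field $K_*$ of degree at least $64\cdot2^7=8192$.

The successive quadratic steps of $K_{64}/\Q$ have breaks $1,3,5,9,13,21$. These are therefore the breaks of $K_{64}/\Q$ in the lower numbering, and its Herbrand function takes the following values.

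\begin{center}
\begin{tabular}{c|ccccccc}
$j$ & $1$ & $3$ & $5$ & $9$ & $13$ & $21$ & $69$\\ \hline
$\varphi_{K_{64}/\Q}(j)$ & $1$ & $2$ & $5/2$ & $3$ & $13/4$ & $7/2$ & $17/4$
\end{tabular}
\end{center}

So $K_{32}$ has breaks $\leq13/4$, and $K_*$ has breaks $\leq17/4$. \qed

\section{Proof of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:final}

\subsection{Galois fields with small breaks}

We use the following result of Harbater \cite[Thm.~2.25]{Ha}: \emph{a Galois extension of $\Q$ of degree $<272$ which is unramified outside $\{2,\infty\}$ has degree a power of $2$.}

\begin{prop}\label{prop:twogroup}
Let $L/\Q$ be a finite Galois extension unramified outside $\{2,\infty\}$. Assume either that $L$ has breaks $\leq13/4$, or that $L$ has breaks $\leq17/4$ and {\rm GRH} holds. Then $\Gal(L/\Q)$ is a $2$-group.
\end{prop}

\begin{proof}
We may enlarge $L$ so that it contains $K_{32}$ in the first case, and $K_*$ in the second. Let $n=[L:\Q]$, let $d_L$ be the discriminant, and let $u_0$ be the bound on the breaks. If $\cG_2$ is a decomposition group at $2$, the $2$-adic valuation of the different is $\int_{-1}^\infty(1-|\cG_2^u|^{-1})\,du\leq u_0+1$. Hence
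\begin{equation}\label{eq:disc}
\tfrac1n\log|d_L|\leq(u_0+1)\log2 .
\end{equation}

In the first case we use Poitou's unconditional bound for totally imaginary fields \cite{Po}, in which $\gamma_{\rm E}$ is Euler's constant:
$$\tfrac1n\log|d_L|\geq\gamma_{\rm E}+\log4\pi-6.860404\,n^{-2/3}.$$
As $\gamma_{\rm E}+\log4\pi-\frac{17}4\log2>0.1623$, we get $n^{2/3}<42.3$, so $n<276$. But $32$ divides $n$. So $n\leq256$, and Harbater's theorem applies.

In the second case, \eqref{eq:disc} and Lemma \ref{lem:ef} below give $n<14\cdot8192$. Let $K\supset K_*$ be the largest subfield of $L$ which is Galois of $2$-power degree over $\Q$, and set $I=\Gal(L/K)$. Then $|I|\leq13$, so $I$ is solvable. By the maximality of $K$, it has no quotient of order $2$.

Suppose that $I\neq1$. There is then an odd prime $\ell$ such that $W=I/I^\ell[I,I]$ is nontrivial. The group $W$ is cyclic of prime order $\leq13$, or is $(\Z/3)^2$. In each case a $2$-subgroup of ${\rm Aut}(W)$ has order $\leq16$. By the Schur--Zassenhaus theorem, $\Gal(L/\Q)$ has a quotient $W\rtimes S$ where $S$ is a $2$-group. The kernel of $S\to{\rm Aut}(W)$ is normal in $W\rtimes S$. Dividing by it, we obtain a quotient of $\Gal(L/\Q)$ of order $\leq13\cdot16<272$ which is not a $2$-group. This contradicts Harbater's theorem.
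\end{proof}

\subsection{End of the proofs}

Let $V$ be an irreducible level one representation of width $\leq10$. After a twist by a power of $\chi$, its weights lie in $[0,10]$. Let $T\subset V$ be a stable lattice. By Propositions \ref{prop:ram} and \ref{prop:twogroup}, $G$ acts on $T/2T$ through a $2$-group. So $V$ is residually unipotent, and Theorem \ref{thm:C} shows that it is a power of $\chi$. This proves Theorem \ref{thm:B}. In width $\leq5$ we use the unconditional case of Proposition \ref{prop:twogroup} instead.

Let now $X$ and $i$ be as in Theorem \ref{thm:A}, and set $V=H^i_{\rm et}(X_{\overline\Q},\Q_2)$. It is unramified outside $2$ by smooth and proper base change. By the comparison theorems of $p$-adic Hodge theory (see \cite{BMS}), it is crystalline at $2$, and each integer $j$ occurs as a Hodge--Tate weight with multiplicity $h^{j,i-j}(X)$. So $V$ is a level one representation of width $\leq i$.

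By Theorem \ref{thm:B}, every irreducible constituent of $V$ is of the form $\Q_2(-j)$. Deligne's purity theorem \cite{De}, applied at the prime $3$, forces $2j=i$. So $V=0$ if $i$ is odd. If $i$ is even, then $V(i/2)$ is crystalline with all its weights equal to $0$, hence unramified at $2$. It is then trivial by Minkowski's theorem. The assertion on the Hodge numbers follows. \qed

\subsection{The explicit formula}

It remains to prove the discriminant bound used above.

\begin{lemma}\label{lem:ef}
Let $L$ be a totally imaginary number field of degree $n$ whose zeta function satisfies the Riemann hypothesis. If $\frac1n\log|d_L|\leq\frac{21}4\log2$, then $n<107400$.
\end{lemma}

\begin{proof}
Let $F$ be an even, compactly supported function of class $\mathcal C^2$, with $F(0)=1$, $F\geq0$ and $\widehat F\geq0$. In the explicit formula for $\zeta_L$, the terms coming from the zeros and from the prime ideals are nonnegative. Dropping them gives \cite{Po,Od}
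$$\frac1n\log|d_L|\geq\gamma_{\rm E}+\log8\pi-I_1-\frac{I_2}n,$$
where
$$I_1=\int_0^\infty\frac{1-F(x)}{2\sinh(x/2)}\,dx,\qquad I_2=4\int_0^\infty F(x)\cosh(x/2)\,dx .$$

We take Odlyzko's function with parameter $22$. Set $\omega=\pi/22$, and let
$$F(x)=\Big(1-\frac{|x|}{22}\Big)\cos\omega x+\frac1\pi\sin\omega|x|\quad\text{for }|x|\leq22,\qquad F(x)=0\quad\text{otherwise}.$$
It is a positive multiple of the convolution square of $1_{[-11,11]}(x)\cos\omega x$, so it has the required properties. For real $s$, a direct integration gives
\begin{equation}\label{eq:laplace}
\int_0^\infty F(x)e^{-sx}dx=\frac s{s^2+\omega^2}+\frac{\omega^2}{11}\cdot\frac{1+e^{-22s}}{(s^2+\omega^2)^2}.
\end{equation}
We have $\omega^2=0.020391\ldots$. Taking $s=\pm1/2$ in \eqref{eq:laplace}, we get
$$I_2=\frac{8\,\omega^2\cosh^2(11/2)}{11\,(1/4+\omega^2)^2}<3037 .$$
Next, $1/(2\sinh(x/2))$ is the sum of the $e^{-sx}$ for $s=\frac12,\frac32,\dots$, and $\sum_{s\geq3/2}s^{-3}=7\zeta(3)-8$. So \eqref{eq:laplace} gives
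\begin{align*}
I_1&\leq\frac{2\omega^2}{1/4+\omega^2}-\frac{\omega^2}{11\,(1/4+\omega^2)^2}+\omega^2\,(7\zeta(3)-8)\\
&<0.15084-0.02535+0.00846<0.134 .
\end{align*}
Finally $\gamma_{\rm E}+\log8\pi-\frac{21}4\log2>0.1623$. Hence $3037/n>0.0283$, and $n<107400$.
\end{proof}

\end{document}
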